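\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\N}{{\mathcal N}}

\begin{document}
\title[Invariant measures for KP-I]{Invariant measures and long time behaviour for the periodic KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite sequence of invariant measures of Gaussian type for the KP-I equation on the two dimensional torus, associated with its higher conservation laws. The roughest of them lives half a derivative below the energy space, and we construct the global flow on its support. We also show that all Sobolev norms of smooth solutions are bounded in time.
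\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to build invariant measures from the higher conservation laws of a two dimensional, quasilinear dispersive equation. For the Benjamin-Ono equation, such a construction was carried out by Deng, Tzvetkov and Visciglia \cite{Deng,TV1,TV2,DTV}.

The KP-I equation reads
\begin{equation}\label{KP}
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u-6u\partial_xu=0,\qquad (x,y)\in\T^2=(\R/2\pi\Z)^2 .
\end{equation}
The unknown is real and has zero mean in $x$ for every $y$. Its Fourier coefficients $u_n$ are thus indexed by $\Z^2_*=\{n=(k,l)\in\Z^2: k\neq0\}$. We set
$$
w(n)=|k|+|l/k|,\qquad \|u\|_\sigma^2=\sum_{n\in\Z^2_*}w(n)^{2\sigma}|u_n|^2,
$$
and call $Z^\sigma$ the corresponding space. The energy space is $Z^1$. Because of its three wave resonances, \eqref{KP} behaves as a quasilinear equation (see \cite{MST1} for the case of the plane). On the torus, Ionescu and Kenig \cite{IK} proved global well-posedness for data more regular than $Z^1$, and Zhang \cite{Zha} proved local well-posedness in a Besov refinement of $Z^1$; see also \cite{KSS}. To our knowledge, no uniqueness result is available with less than one $x$ derivative in $L^2$.

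Equation \eqref{KP} has infinitely many formal conservation laws \cite{ZS}. As observed in \cite{MST2}, on the plane the higher ones contain meaningless expressions such as $\partial_x^{-1}\partial_y(u^2)$. On the torus they can be defined as follows. Let $D=\partial_x^{-1}\partial_y-i\partial_x$, let $P_{\neq0}$ remove the mean in $x$, and put
\begin{equation}\label{rec}
v_0=u,\quad v_{j+1}=Dv_j+P_{\neq0}\sum_{a+b=j-1}v_av_b,\qquad E_j(u)=\frac12\sum_{a+b=2j}\int v_av_b .
\end{equation}
Integrals are taken for the normalized measure on $\T^2$. Then $E_0$ is the mass, $E_1$ is the energy, and $E_j=Q_j+V_j$, where $V_j$ is at least cubic and
$$
Q_j(u)=\frac12\sum_n q_j(n)|u_n|^2,\qquad q_j(n)=\frac{(l/k+k)^{2j+1}-(l/k-k)^{2j+1}}{2k}\approx w(n)^{2j}.
$$

We now describe the measures. Fix an integer $s\geq2$ and let $\mu_s$ be the law of
\begin{equation}\label{series}
\sum_{n\in\Z^2_*}\frac{g_n}{\sqrt{q_s(n)}}\,e^{i(kx+ly)},
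\end{equation}
where $(g_n)_{k>0}$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. There are about $N^3$ frequencies with $w(n)\leq N$, so $\mu_s(Z^\sigma)=1$ if and only if $\sigma<s-3/2$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $R>0$ we set
\begin{equation}\label{density}
F_{s,R}(u)=\Big(\prod_{j=0}^{s-2}\chi\big(E_j(u)/R\big)\Big)e^{-V_s(u)},\qquad d\rho_{s,R}=F_{s,R}\,d\mu_s .
\end{equation}
In Section \ref{S4} we define $V_s$ almost surely and show that $F_{s,R}\in L^p(\mu_s)$ for all $p<\infty$. The sets $\{F_{s,R}>0\}$, $R=1,2,\dots$, cover a set of full $\mu_s$ measure.

For dyadic $N\geq1$, let $\Pi_N$ be the projector on $\{N\leq w(n)<2N\}$, and let
$$
\|u\|_{B^\sigma}=\sum_NN^\sigma\|\Pi_Nu\|_{L^\infty},\qquad \B_s=\bigcap_{\sigma<s-3/2}B^\sigma .
$$
The space $\B_s$ is a separable Fr\'echet space, and $B^\sigma\subset Z^\sigma$. We write \eqref{KP} as $\partial_tu=X(u)$, with
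$$
X(u)=\A u+3\partial_x(u^2),\qquad (\A u)_n=i\omega(n)u_n,\qquad \omega(n)=k^3+3l^2/k .
$$
A \emph{solution} is a path $u\in C(\R;Z^0)$ such that
\begin{equation}\label{sol}
u_n(t)=u_n(0)+\int_0^tX_n(u(t'))\,dt'\qquad\text{for all } n,\ t.
\end{equation}
A \emph{controlled random solution} is a random family of continuous functions $u_n(t)$ with two properties. The law of $u(t)$ has a density with respect to $\mu_s$ which is bounded in $L^2(\mu_s)$, locally uniformly in $t$, and \eqref{sol} holds almost surely.

\begin{thm}\label{main}
Let $s\geq2$ be an integer. There are a Borel set $\Sigma_s\subset\B_s$ with $\mu_s(\Sigma_s)=1$ and a group $(\Phi(t))_{t\in\R}$ of Borel bijections of $\Sigma_s$ such that:
\begin{enumerate}
\item for every $u_0\in\Sigma_s$, the path $t\mapsto\Phi(t)u_0$ is a solution and belongs to $C(\R;\B_s)$;
\item for every $R>0$, the measure $\rho_{s,R}$ is invariant under $\Phi(t)$;
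\item every controlled random solution satisfies, almost surely, $u(t)=\Phi(t)u(0)$ for all $t$. If $s\geq3$, then $\Phi(t)u_0$ is the only solution with datum $u_0$ such that $\partial_xu\in L^1_{loc}(\R;L^\infty)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{recur}
The flow $\Phi$ preserves a probability measure equivalent to $\mu_s$. For $\mu_s$ almost every $u_0$ there are times $t_i\to\infty$ such that $\Phi(t_i)u_0\to u_0$ in $Z^\sigma$ for every $\sigma<s-3/2$.
\end{cor}

The analysis of the $E_j$ also yields a deterministic statement, which we have not found in the literature for large $j$.

\begin{thm}\label{bounded}
For every integer $j\geq0$, every smooth solution of \eqref{KP} satisfies $\sup_t\|u(t)\|_j\leq C(j,\|u(0)\|_j)$. In particular all its Sobolev norms are bounded in time.
\end{thm}

Sequences of invariant measures of this kind go back to Zhidkov \cite{Zhi}. Besides the Benjamin-Ono equation, such measures are known for the derivative NLS \cite{GLV}, the intermediate long wave equation \cite{CLO} and the complex modified KdV equation \cite{LPSV}. All these models are one dimensional. In higher dimension, smooth Gaussian measures are known to be quasi-invariant for some semilinear equations \cite{ST}, and even this can fail \cite{Coe}. We know of no earlier invariance or quasi-invariance result for Gaussian type measures under \eqref{KP}. The Gibbs measure, that is $s=1$, is not covered here: $\int u^3$ has infinite variance under $\mu_1$.

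The proof of Theorem \ref{main} meets three difficulties.

The first is that $w$ is not subadditive, so the terms of $E_j$ do not obey the usual tame estimates. We use instead that $w$ is submultiplicative.

The second is that $E_s$ is not conserved by truncations of \eqref{KP}. Here we follow the key idea of \cite{TV2,DTV}: the loss of conservation is estimated only at time zero, where the field is Gaussian and orthogonality is available. As in \cite{DTV}, the main term is borderline and we take two successive limits. We truncate separately in $l$ and in $k$. The main term then stays bounded in $L^2(\mu_s)$ and tends to zero weakly. This gives the stationary Liouville equation, from which the superposition principle \cite{AT} produces global solutions. That use of the superposition principle is taken from \cite{AFS}.

The third is uniqueness for $s=2$, where solutions have less than half a derivative. We average the linearized equation over frequency dependent time intervals, in the spirit of \cite{KT,IKT}. The averaged operator is again estimated at time zero, now as a Gaussian random matrix. Random matrix bounds were brought to dispersive equations in \cite{B96} and developed in \cite{DNY}. The estimate loses the square root of a logarithm, which is absorbed by a Gronwall argument similar to the one in \cite{B00}.

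We close the introduction with some notation. We write $n_i=(k_i,l_i)$ and $w_i=w(n_i)$, and likewise with primes. We set $|u|_{\sigma,p}=\|w(n)^\sigma u_n\|_{\ell^p}$. The letter $\Lambda$ denotes a finite subset of $\Z^2_*$ with $\Lambda=-\Lambda$, and $\pi=\pi_\Lambda$ is the associated projector. Implicit constants may depend on $j$, $s$ and the exponents, but never on $\Lambda$.

\section{Deterministic theory}
This section establishes the properties of the functionals \eqref{rec}.

\begin{prop}\label{det}
Let $j\geq0$.
\begin{enumerate}
\item $E_j$ is real, and $E_j'(u)X(u)=0$ for every smooth $u\in Z^0$.
\item $V_j=\sum_{m=3}^{j+2}V_{j,m}$, where
$$
V_{j,m}(u)=\sum_{n_1+\dots+n_m=0}a_{j,m}(n_1,\dots,n_m)\,u_{n_1}\cdots u_{n_m}.
$$
The multipliers are real, even and symmetric, and
\begin{equation}\label{mult}
|a_{j,m}|\lesssim(w_1\cdots w_m)^{j+2-m},\qquad |a_{j,3}|\lesssim\max(w_1,w_2,w_3)^{2j-2}.
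\end{equation}
\item $E_j$ is continuous on $Z^j$ and bounded on bounded sets. If $u\in Z^j$ and $|E_i(u)|\leq A$ for $0\leq i\leq j$, then $\|u\|_j\leq C(j,A)$.
\end{enumerate}
\end{prop}

\subsection{The weight}
Comparison with an integral gives, for $\alpha>1$ and $\alpha>3$ respectively,
\begin{equation}\label{count}
\sum_{l:\,w(k,l)\geq A}w(k,l)^{-\alpha}\lesssim|k|\max(A,|k|)^{1-\alpha},\qquad \sum_{n:\,|k|\geq r}w(n)^{-\alpha}\lesssim r^{3-\alpha}.
\end{equation}
By H\"older's inequality it follows that
\begin{equation}\label{emb}
|u|_{\sigma,p}\lesssim\|u\|_{\sigma'}\qquad\text{if } 1\leq p\leq2,\quad \sigma'>\sigma+3(1/p-1/2).
\end{equation}
We shall often use Young's inequality in the form
\begin{equation}\label{young}
\sum_{n_1+\dots+n_m=0}\ \prod_i|f_i(n_i)|\leq\prod_i\|f_i\|_{\ell^{p_i}},\qquad \sum_i\frac1{p_i}=m-1 .
\end{equation}
Since $w\leq|k|+|l|\leq2w^2$, the space $\bigcap_\sigma Z^\sigma$ consists of the smooth functions with zero mean in $x$.

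\begin{lem}\label{sub}
If $n=n_1+\dots+n_m$ and $n,n_1,\dots,n_m\in\Z^2_*$, then $w(n)\leq3m\,w_1\cdots w_m$.
\end{lem}
\begin{proof}
We may assume $m\geq2$ and $w_1\geq w_2\geq\dots\geq1$. Let $\kappa=\sum_{i\geq2}|k_i|\leq(m-1)w_2$. Then $|k|\leq w_1+\kappa$ and $|l|\leq w_1\sum_i|k_i|\leq w_1(|k|+2\kappa)$. Hence $w(n)\leq2w_1+3\kappa w_1$.
\end{proof}

\subsection{The conservation laws}
We prove part (1) by expanding a Floquet exponent of the Lax operator, a classical device (see \cite{Kr}). Let
$$
\mathcal L=i\partial_y+\partial_x^2-u,\qquad \mathcal M=-4\partial_x^3+6u\partial_x+3u_x-3i(\partial_x^{-1}u_y).
$$
A direct computation shows that $[\mathcal M,\mathcal L]$ is the multiplication by $-X(u)$. Conjugating both operators by $e^{-i(zx/2+z^2y/4)}$, we obtain operators $\mathcal L_z$, $\mathcal M_z$ that are polynomial in $z$ and have the same commutator. Explicitly,
$$
\mathcal L_z=i\partial_y+\partial_x^2-iz\partial_x-u .
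$$
We work with formal Laurent series in $1/z$ whose coefficients are smooth functions on $\T^2$. Complex conjugation acts on the coefficients only, so $\mathcal L_z$ is symmetric.

Let $v=\sum_{j\geq0}v_jz^{-j-1}$ and $\mathcal E=\int v^2$. The coefficient of $z^{-2j-2}$ in $\mathcal E$ is $2E_j$, and \eqref{rec} says that $(z-D)v=u+P_{\neq0}v^2$. The function $\mathcal E-(1-P_{\neq0})v^2$ depends only on $y$ and has zero mean. Let $\theta(y)$ be its mean zero primitive, and set $\phi=\exp(i\partial_x^{-1}v+i\theta)=1+O(1/z)$. Then
$$
\phi^{-1}\mathcal L_z\phi=(z-D)v-v^2-u-\theta'=-\mathcal E .
$$
Since $\int\bar\phi\phi$ is invertible, the symmetry of $\mathcal L_z$ shows that $\mathcal E$ is real. Now differentiate $(\mathcal L_z+\mathcal E)\phi=0$ with respect to $u$ in the direction $X(u)$, denoting this derivative by a dot. As $\dot{\mathcal L}_z=[\mathcal M_z,\mathcal L_z]$, we find
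$$
(\mathcal L_z+\mathcal E)(\dot\phi-\mathcal M_z\phi)+\dot{\mathcal E}\phi=0 .
$$
Integrating against $\bar\phi$ gives $\dot{\mathcal E}=0$, which proves (1).

\subsection{The multilinear bounds}
The symbol of $D$ is $\sigma(n)=l/k+k$, and $\max(|\sigma(n)|,|\sigma(-n)|)=w(n)$. The linear part of $v_j$ is $D^ju$, so the quadratic part of $E_j$ has symbol $\sum_{a+b=2j}\sigma(n)^a\sigma(-n)^b=q_j(n)$. This lies between $w^{2j}/2$ and $(2j+1)w^{2j}$, because $\sum_{a=0}^{2j}t^a\geq1/2$ on $[-1,1]$.

By induction on \eqref{rec}, a term of degree $m$ in $v_j$ contains $j+2-2m$ operators $D$. Thus a term of degree $m$ in $E_j$ contains $2(j+2-m)$ of them. Its multiplier is a product of indicator functions and of $2(j+2-m)$ factors $\sigma(n_S)$, where $S$ is a proper subset of $\{1,\dots,m\}$ and $n_S=\sum_{i\in S}n_i\in\Z^2_*$. Since $n_S=-n_{S^c}$, Lemma \ref{sub} gives
$$
w(n_S)^2=w(n_S)w(n_{S^c})\lesssim w_1\cdots w_m .
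$$
When $m=3$, each $n_S$ is one of the $\pm n_i$. This proves \eqref{mult}. The multipliers are real and can be symmetrized. They are then even, because $V_{j,m}$ is real. This proves (2).

We now apply \eqref{young} with equal exponents, and then \eqref{emb}:
\begin{equation}\label{crude}
|V_{j,m}(u)|\lesssim\|u\|_\sigma^m\qquad\text{for }\ \sigma>j+2-m+\tfrac32-\tfrac3m .
\end{equation}
We may take $\sigma=j-2/5$ if $m=3$, $\sigma=j-1$ if $m=4$, and $\sigma=j-2$ if $m\geq5$. In particular $E_j$ is continuous on $Z^j$ and bounded on bounded sets. By interpolation,
$$
|V_j(u)|\leq C(\|u\|_{j-1})\big(1+\|u\|_j^{9/5}\big).
$$
As $9/5<2$, part (3) follows by induction on $j$. This completes the proof of Proposition \ref{det}. Theorem \ref{bounded} follows from (1) and (3).\hfill$\Box$

\section{Orthogonality of Gaussian monomials}
We call $(n_1,\dots,n_m)\in(\Z^2_*)^m$ \emph{paired} if $n_i+n_j=0$ for some $i\neq j$, and \emph{unpaired} otherwise. A triple with zero sum is unpaired. A paired quadruple with zero sum is a permutation of some $(n,-n,n',-n')$. The following lemma is standard; compare \cite[Section 3]{DTV}.

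\begin{lem}\label{orth}
If $c$ is supported on unpaired $m$-tuples and $p<\infty$, then
$$
\Big\|\sum c(n_1,\dots,n_m)\,g_{n_1}\cdots g_{n_m}\Big\|_{L^p}\lesssim\|c\|_{\ell^2}.
$$
If moreover each tuple in the support contains a frequency with $|k|>K$, the sum is orthogonal to every square integrable function of $(g_n)_{|k|\leq K}$.
\end{lem}
\begin{proof}
The joint law of the $g_n$, $k>0$, is invariant under independent rotations of their phases. An unpaired monomial transforms by a character which determines the tuple up to a permutation. This gives the case $p=2$ and the last claim. The other values of $p$ follow by hypercontractivity.
\end{proof}

When we substitute \eqref{series} in a multilinear expression, the word \emph{coefficient} refers to the factor in front of $g_{n_1}\cdots g_{n_m}$.

\section{On the construction of the measures $d\rho_{s,R}$}\label{S4}
We fix $s\geq2$ from now on. The aim of this section is the following result.

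\begin{prop}\label{meas}
Let $\Lambda$ run through an increasing sequence exhausting $\Z^2_*$. Then $V_s(\pi u)$ converges in $L^2(\mu_s)$ to a limit $V_s(u)$ which does not depend on the sequence. For all $A,p<\infty$,
\begin{equation}\label{expint}
\sup_\Lambda\int_{\|\pi u\|_{s-2}\leq A}e^{p|V_s(\pi u)|}\,d\mu_s<\infty .
\end{equation}
Consequently $F_{s,R}(\pi u)\to F_{s,R}(u)$ in $L^p(\mu_s)$ for every $p<\infty$.
\end{prop}

By \eqref{crude}, the terms $V_{s,m}$ with $m\geq5$ are controlled by $\|u\|_{s-2}$, which has all moments under $\mu_s$. It therefore suffices to study $W=V_{s,3}+V_{s,4}$. By \eqref{mult} and Lemma \ref{sub}, for $0\leq\delta\leq1$,
\begin{equation}\label{cubic}
|a_{s,3}|\lesssim w_1^{s-\delta}(w_2w_3)^{s-2+\delta}\qquad\text{if } w_1\gtrsim\max(w_2,w_3).
\end{equation}

\begin{lem}\label{L2}
$W(\pi u)$ is bounded in $L^2(\mu_s)$, uniformly in $\Lambda$, and it converges in $L^2(\mu_s)$ to a limit independent of the exhausting sequence.
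\end{lem}
\begin{proof}
If $w_1$ is the largest weight, the coefficient of $V_{s,3}$ is $O((w_2w_3)^{-2})$ by \eqref{cubic}. The coefficient of $V_{s,4}$ is $O((w_1w_2w_3w_4)^{-2})$. Since $\sum w^{-4}<\infty$, both are square summable, and the second is summable over paired quadruples. We conclude by Lemma \ref{orth}.
\end{proof}

For $Y=\pi Y$ we define
$$
\Theta(Y)=|W(Y)|+\sup_{h=\pi h,\ \|h\|_s\leq1}|W'(Y)h|+|Y|_{s-2,5/3}+|Y|_{s-1/10,\infty}.
$$

\begin{lem}\label{shift}
Let $Y=\pi Y$, $h=\pi h$ and $\lambda\geq1$. If $\Theta(Y)\leq A$, $\|h\|_{s-2}\leq A$ and $\|h\|_s\leq\lambda$, then $|W(Y+h)|\leq C_A\lambda^{11/6}$.
\end{lem}
\begin{proof}
By \eqref{emb} and interpolation,
$$
|h|_{s-2,5/3}\lesssim\lambda^{1/6},\qquad |h|_{s-2,10/9}\lesssim\lambda^{2/3},\qquad |h|_{s-19/10,1}\lesssim\lambda^{5/6}.
$$
We expand $W(Y+h)$. The terms with at most one factor $h$ are $O(\lambda)$, by the definition of $\Theta$. In the other terms, $f$ and $f'$ stand for $Y$ or $h$. By \eqref{mult} and \eqref{young}, the quartic ones are bounded by
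$$
|h|_{s-2,10/9}^2\,|f|_{s-2,5/3}\,|f'|_{s-2,5/3}\lesssim\lambda^{5/3}.
$$
For the cubic ones we use \eqref{cubic}. If the largest weight falls on a factor $h$, we take $\delta=0$ and get
$$
\|h\|_s\,|h|_{s-2,10/9}\,|f|_{s-2,5/3}\lesssim\lambda^{11/6}.
$$
If it falls on $Y$, we take $\delta=1/10$ and get $|Y|_{s-1/10,\infty}|h|^2_{s-19/10,1}\lesssim\lambda^{5/3}$.
\end{proof}

\noindent{\em Proof of Proposition \ref{meas}.}
The convergence of $V_s(\pi u)$ follows from Lemma \ref{L2}. Next, $\int\Theta(\pi u)\,d\mu_s\leq C_0$ uniformly in $\Lambda$. For the first two terms of $\Theta$ this is Lemma \ref{L2}, since the Gaussian gradient of a quartic polynomial has $L^2$ norm at most twice that of the polynomial. For the last two, we use $\sum w^{-10/3}<\infty$ and $\ell^{40}\subset\ell^\infty$.

Thus $\{\Theta\leq2C_0\}$ has measure at least $1/2$. By the Gaussian isoperimetric inequality \cite{Bor}, outside a set of measure $e^{-\lambda^2/2}$ we can write $\pi u=Y+h$ with $\Theta(Y)\leq2C_0$ and $\|h\|_s\lesssim\lambda$. If also $\|\pi u\|_{s-2}\leq A$, then $\|h\|_{s-2}\leq A+2C_0$. Lemma \ref{shift} therefore gives
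$$
\mu_s\big(\|\pi u\|_{s-2}\leq A,\ |V_s(\pi u)|>C_A\lambda^{11/6}\big)\leq e^{-\lambda^2/2},\qquad\lambda\geq1 .
$$
This implies \eqref{expint}.

By Proposition \ref{det} (3), $\|\pi u\|_{s-2}\leq C(R)$ wherever the cut-offs in \eqref{density} do not vanish, and $E_j(\pi u)\to E_j(u)$ almost surely for $j\leq s-2$. Hence $F_{s,R}(\pi u)$ converges in measure and is bounded in every $L^p(\mu_s)$.\hfill$\Box$

\medskip
Note that $\rho_{s,R}\neq0$, since $\mu_s$ charges every ball of $Z^{s-2}$.

\section{Gaussian bounds at time zero}
Consider the Galerkin truncation $\partial_tv=\pi X(v)$, $v(0)=\pi u$. The derivative of $E_j(v)$ at $t=0$ is
$$
D_j^\Lambda(u)=E_j'(\pi u)\,\pi X(\pi u).
$$

\begin{prop}\label{zero}
There is an increasing sequence $(\Lambda_K)_{K\geq1}$ exhausting $\Z^2_*$ along which $D_j^{\Lambda_K}\to0$ strongly in $L^2(\mu_s)$ for $0\leq j\leq s-2$, and $D_s^{\Lambda_K}\to0$ weakly in $L^2(\mu_s)$.
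\end{prop}

By Proposition \ref{det} (1), $D^\Lambda_j=-E_j'(\pi u)(1-\pi)X(\pi u)$. Neither $Q_j$ nor $\A$ contributes to this expression. Hence $D_j^\Lambda=\sum_{m=3}^{j+2}D_{j,m}^\Lambda$, where
\begin{equation}\label{defect}
D_{j,m}^\Lambda=-3im\sum a_{j,m}(n_1,\dots,n_m)\,k_m\,u_{n_1}\cdots u_{n_{m-1}}u_{n'}u_{n''}.
\end{equation}
The sum runs over $n_1,\dots,n_{m-1},n',n''\in\Lambda$ such that
$$
n_m:=n'+n''\in\Z^2_*\setminus\Lambda,\qquad n_1+\dots+n_m=0 .
$$
We split the proof into three lemmas.

\begin{lem}\label{low}
If $j+2-m\leq s-3$, then $D^\Lambda_{j,m}\to0$ in $L^2(\mu_s)$ along any increasing exhausting sequence.
\end{lem}
\begin{proof}
By \eqref{mult} and Lemma \ref{sub}, the coefficient is bounded by a multiple of
$$
(w'+w'')(w_1\cdots w_{m-1}w'w'')^{-3}.
$$
We have $w^{-2}\in\ell^2$, and $w^{-3}\in\ell^p$ for all $p>1$. By \eqref{young}, this bound is summable over all $(m+1)$-tuples with zero sum. Each tuple eventually leaves the range of summation, so dominated convergence applies.
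\end{proof}

Only $D^\Lambda_{s,3}$ and $D^\Lambda_{s,4}$ remain. We take $\Lambda=\{|k|\leq K,\ |l|\leq L\}$ and first let $L\to\infty$ with $K$ fixed. The coefficients are then $O_K(\prod\langle l\rangle^{-1})$, the product running over the $m+1$ frequencies. This is summable by Young's inequality on $\Z$. So $D^\Lambda_{s,m}$ converges in $L^2(\mu_s)$ to the absolutely convergent sum $D^K_m$ obtained by replacing $\Lambda$ in \eqref{defect} with the strip $\{|k|\leq K\}$.

In $D_m^K$ we have $K<|k_m|\leq2K$, while $k_1,\dots,k_{m-1},k',k''$ are at most $K$ in size. In particular
\begin{equation}\label{tame}
K\leq w_m\leq w'+w'' .
\end{equation}

\begin{lem}\label{three}
$D^K_3$ is bounded in $L^2(\mu_s)$ and tends weakly to $0$ as $K\to\infty$.
\end{lem}
\begin{proof}
Change the sign of all frequencies in a paired quadruple. The monomial, which has the form $|g_n|^2|g_{\tilde n}|^2$, is unchanged. The coefficient changes sign, because $a_{s,3}$ is even. Hence the paired terms cancel.

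For the unpaired terms we use Lemma \ref{orth}. Let $r=|k_3|-K\geq1$. Since $k_3=k'+k''=-k_1-k_2$, the four numbers $|k_1|,|k_2|,|k'|,|k''|$ are at least $r$. By \eqref{tame} and \eqref{count}, for fixed $n_3$,
$$
\sum_{n'+n''=n_3}(w'w'')^{-2s}\lesssim w_3^{-2s}\sum_{|k|\geq r}w(n)^{-2s}\lesssim w_3^{-2s}r^{-1}.
$$
By symmetry we may assume $w_1\geq w_2$. As in \eqref{tame} we have $w_3\leq w_1+w_2\leq2w_1$, so \eqref{cubic} applies with $\delta=0$. Therefore
$$
\|D_3^K\|^2_{L^2(\mu_s)}\lesssim K^2\sum_{r\geq1}r^{-1}\sum_{|k_3|=K+r}w_3^{-4}\sum_{|k_2|\geq r}w_2^{-4}\lesssim K^2\sum_{r\geq1}r^{-1}K^{-2}r^{-1}\lesssim1 .
$$
Finally, each quadruple contains a frequency with $|k|>K/2$. By Lemma \ref{orth}, $D^K_3$ is orthogonal to any given polynomial in the $g_n$ once $K$ is large. Such polynomials are dense in $L^2(\mu_s)$.
\end{proof}

\begin{lem}\label{four}
$\|D_4^K\|_{L^2(\mu_s)}\lesssim K^{-1}$.
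\end{lem}
\begin{proof}
We may assume $w'\geq w''$, so that $w'\geq w_4/2\geq K/2$ by \eqref{tame}. By \eqref{mult}, the coefficient is
$$
O\big(K(w_1w_2w_3w'w'')^{-2}\big).
$$
For the unpaired terms, we bound $(w')^{-2}$ by $4K^{-2}$ and sum the squares freely over the other four frequencies. By Lemma \ref{orth} these terms contribute $O(K^{-1})$.

A paired tuple consists of a pair $(n,-n)$ and a triple with zero sum, which is unpaired. We assign one such pair to each paired tuple. We then use the triangle inequality in $n$, H\"older's inequality and Lemma \ref{orth}.

If $n'$ belongs to the triple, we bound $(w')^{-2}$ as before and obtain $K\cdot K^{-2}\sum_nw(n)^{-4}\lesssim K^{-1}$.

If $n'$ belongs to the pair, then $n''$ belongs to the triple, since $n'+n''\neq0$. Moreover $w''\geq|k''|\geq K+1-|k'|$. By \eqref{count}, the contribution is at most a multiple of
$$
K\sum_{0<|k'|\leq K}(K+1-|k'|)^{-2}\sum_{l':\,w'\geq K/2}(w')^{-4}\lesssim K^{-1}.\qedhere
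$$
\end{proof}

\noindent{\em Proof of Proposition \ref{zero}.}
Take $\Lambda_K=\{|k|\leq K,\ |l|\leq L(K)\}$, where $L(K)$ increases so fast that $\|D^{\Lambda_K}_{s,m}-D^K_m\|_{L^2(\mu_s)}\leq1/K$ for $m=3,4$. Then combine Lemmas \ref{low}, \ref{three} and \ref{four}.\hfill$\Box$

\section{Infinitesimal invariance of $d\rho_{s,R}$}
In this section we construct stationary solutions.

\begin{prop}\label{stat}
For every $R>0$ there is a controlled random solution such that, for every $t$, the law of $u(t)$ is the normalization of $\rho_{s,R}$. Moreover, almost every path of any controlled random solution belongs to $C(\R;\B_s)$.
\end{prop}

A \emph{cylindrical function} is a bounded $C^1$ function of finitely many $u_n$ with bounded gradient. We shall use the bound
\begin{equation}\label{Xn}
|X_n(u)|\lesssim w(n)^3(1+\|u\|_0^2).
\end{equation}

\begin{lem}\label{liouville}
For every cylindrical function $\varphi$, we have $\int\varphi'(u)X(u)\,d\rho_{s,R}=0$.
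\end{lem}
\begin{proof}
Let $\Lambda=\Lambda_K$, with $K$ so large that $\varphi$ depends only on $\pi u$. On the range of $\pi$, the field $\pi X$ is Hamiltonian, hence divergence free. The measure $F_{s,R}(\pi u)\,d\mu_s$ projects there to a multiple of the compactly supported density $e^{-E_s}\prod_j\chi(E_j/R)$. Integrating by parts, we get
\begin{multline*}
\int\varphi'(u)\pi X(\pi u)\,F_{s,R}(\pi u)\,d\mu_s\\
=\int\varphi\Big(D_s^\Lambda F_{s,R}(\pi u)-\sum_{j=0}^{s-2}D_j^\Lambda F^{(j)}(\pi u)\Big)d\mu_s .
\end{multline*}
Here $F^{(j)}$ is obtained from $F_{s,R}$ by replacing $\chi(E_j/R)$ with $R^{-1}\chi'(E_j/R)$.

Let $K\to\infty$. By Proposition \ref{meas}, $F_{s,R}(\pi u)$ converges strongly in $L^2(\mu_s)$. By \eqref{expint} and Proposition \ref{det} (3), $F^{(j)}(\pi u)$ is bounded in $L^2(\mu_s)$. So the right hand side tends to $0$ by Proposition \ref{zero}. The left hand side tends to the required integral, since $X_n(\pi u)\to X_n(u)$ in $L^2(\mu_s)$ for each $n$.
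\end{proof}

\noindent{\em Proof of Proposition \ref{stat}.}
We use the superposition principle in $\R^\infty$ \cite[Theorem 7.1]{AT}, in the following stationary form. Let $\rho$ be a probability measure on $\R^\infty$, and let $X$ be a Borel vector field with components in $L^1(\rho)$. Suppose that $\int\varphi'X\,d\rho=0$ for all cylindrical $\varphi$. Then there is a probability measure on $C([0,1];\R^\infty)$, concentrated on integral curves of $X$, all of whose time marginals equal $\rho$.

By \eqref{Xn} and Lemma \ref{liouville}, this applies to the normalization of $\rho_{s,R}$. We glue copies of the resulting process at integer times, conditionally independently given the endpoints. This gives a process defined for $t\in\R$, which is controlled because $F_{s,R}\in L^2(\mu_s)$.

Now let $u$ be any controlled random solution. By the Cauchy-Schwarz inequality, every Borel function $\Psi\geq0$ satisfies
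\begin{equation}\label{timezero}
\E\,\Psi(u(t))\leq C_T\|\Psi\|_{L^2(\mu_s)},\qquad|t|\leq T .
\end{equation}
Under $\mu_s$, the value of $\Pi_Nu$ at a point is Gaussian with variance $O(N^{3-2s})$. Bernstein's inequality gives $\|\Pi_Nu\|_{L^\infty}\lesssim N^{3/q}\|\Pi_Nu\|_{L^q}$ for large $q$. Together with \eqref{Xn} and \eqref{timezero}, this shows that for all $p<\infty$, $\epsilon>0$ and $|t|,|t'|\leq T$,
$$
\big(\E\|\Pi_N(u(t)-u(t'))\|_{L^\infty}^p\big)^{1/p}\lesssim\min\big(N^{3/2-s+\epsilon},\,N^6|t-t'|\big).
$$
Hence, for $\sigma<s-3/2$, there is $\theta>0$ independent of $p$ such that
$$
\E\|u(t)-u(t')\|^p_{B^\sigma}\lesssim|t-t'|^{\theta p}.
$$
Also $u(0)\in B^\sigma$ almost surely. By Kolmogorov's criterion, $u$ has a modification that is continuous in $B^\sigma$. It is indistinguishable from $u$, since each $u_n$ is continuous.\hfill$\Box$

\section{Invariance of $d\rho_{s,R}$}
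The last ingredient is a uniqueness statement.

\begin{prop}\label{uniq}
There is a Borel set $\U_s\subset C(\R;\B_s)$ of solutions with the following properties. It is invariant under time translations. It contains almost every path of every controlled random solution. Two elements of $\U_s$ which agree at $t=0$ are equal.
\end{prop}

\begin{proof}[Proof for $s\geq3$]
Let $\U_s$ be the set of all solutions in $C(\R;\B_s)$. The second property follows from Proposition \ref{stat}. Since $s-3/2>1$ and $\|\partial_xu\|_{L^\infty}\lesssim\|u\|_{B^1}$, it remains to prove uniqueness among solutions with $\partial_xu\in L^1_{loc}(\R;L^\infty)$. If $u$ and $\tilde u$ are two solutions, then $d=u-\tilde u$ solves
\begin{equation}\label{diff}
\partial_td=\A d+\partial_x(Ud),\qquad U=3(u+\tilde u).
\end{equation}
In this class the last term lies in $L^1_{loc}(\R;L^2)$. Thus $\frac{d}{dt}\|d\|_0^2=\int(\partial_xU)d^2$, and Gronwall's lemma concludes.
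\end{proof}

The case $s=2$ is treated in Section \ref{S8}.

\medskip
\noindent{\em Proof of Theorem \ref{main} and Corollary \ref{recur}.}
The map $u\mapsto u(0)$ is continuous and injective on the Borel set $\U_s$. By the Lusin-Souslin theorem, its image $\Sigma_s$ is Borel and its inverse is Borel. We define $\Phi(t)u(0)=u(t)$ for $u\in\U_s$. This is a group because $\U_s$ is translation invariant. Statements (1) and (3) follow from Proposition \ref{uniq} and from its proof for $s\geq3$.

Applied to the process of Proposition \ref{stat}, statement (3) shows that $\rho_{s,R}$ is carried by $\Sigma_s$ and is invariant. Finally,
$$
\rho=\sum_{R=1}^\infty2^{-R}\,\frac{\rho_{s,R}}{\rho_{s,R}(\Sigma_s)}
$$
is an invariant probability measure equivalent to $\mu_s$. Hence $\mu_s(\Sigma_s)=1$. The Poincar\'e recurrence theorem in the separable metric space $\B_s$ gives the corollary.\hfill$\Box$

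\section{The measure $d\rho_{2,R}$ and uniqueness below the energy space}\label{S8}
In this section we prove Proposition \ref{uniq} for $s=2$.

\subsection{The averaged operators}
Let $(P_N)_{N\geq1}$ be a smooth Littlewood-Paley decomposition in $x$ only, with the symbol of $P_N$ supported in $N/2\leq|k|\leq2N$. For dyadic $N,M\geq1$ we set
$$
L=\max(N,M),\qquad \tau=L^{-1}M^{-3/5},\qquad \|f\|_*=\sup_N\|P_Nf\|_{L^2},
$$
and we define an operator on $Z^0$ by
$$
T_{N,M}(U)=N^{-4/5}\,|\partial_x|^{2/5}\,[P_N^2\partial_x,\,P_MU]\,|\partial_x|^{2/5}.
$$
Here $P_MU$ acts by multiplication. The Fourier kernel of $T_{N,M}(U)$ has the form $b(k,k')U_{n-n'}$.

On the support of $b$ we have $|k-k'|\approx M$, and one of $|k|,|k'|$ lies in $[N/2,2N]$. Moreover $k$ and $k'$ both belong to a set $I$, namely $\{N/4\leq|k|\leq4N\}$ if $M\leq N/8$, and $\{1\leq|k|\leq4L\}$ otherwise. In both cases $L/|k|\lesssim M$ on $I$, and $I$ meets $O(\log2M)$ dyadic blocks.

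The symbol of $P_N^2\partial_x$ has size $O(N)$ and is uniformly Lipschitz. Distinguishing the cases $M\leq N/8$, $N/8<M\leq 8N$ and $M>8N$, we find
\begin{equation}\label{kernel}
|b(k,k')|\lesssim M\big(\min(|k|,|k'|)/L\big)^{2/5}.
\end{equation}
The usual commutator estimate bounds the norm of $[P_N^2\partial_x,P_MU]$ on $L^2$ by $C\min(M,N)\|P_MU\|_{L^\infty}$. The two fractional derivatives cost $(NL)^{2/5}$. Hence
\begin{equation}\label{op}
\|T_{N,M}(U)\|\lesssim M\|P_MU\|_{L^\infty}.
\end{equation}
Any operator $T$ whose kernel is supported in $k,k'\in I$ satisfies
\begin{equation}\label{form}
|\langle Tf,g\rangle|\lesssim\log(2M)\,\|T\|\,\|1_If\|_*\|1_Ig\|_* ,
\end{equation}
where $1_I$ is the projector on $\{k\in I\}$.

For a path $u\in C(\R;\B_2)$ and $K\geq2$ we define
\begin{align*}
\overline T_{N,M}[u](t)&=\frac1\tau\int_0^\tau e^{r\A}\,T_{N,M}(u(t-r))\,e^{-r\A}\,dr,\\
\Gamma_K[u](t)&=\sum_M\log(2M)\max_{N\leq K}\|\overline T_{N,M}[u](t)\| .
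\end{align*}
The reflection $\check u(t,x,y)=u(-t,-x,y)$ maps solutions to solutions. It also preserves the class of controlled random solutions, since $\mu_2$ is invariant under $x\mapsto-x$. We let $\U_2$ be the set of solutions $u\in C(\R;\B_2)$ such that, for every $T$,
\begin{equation}\label{class}
\int_{-T}^T\big(\Gamma_K[u]+\Gamma_K[\check u]\big)\,dt=o(\log K)\qquad\text{as } K\to\infty .
\end{equation}
This is a Borel set, invariant under time translations and under the reflection.

\subsection{The random matrix bound}
We first consider linear waves. Let
$$
G_{N,M}(u)=\frac1\tau\int_0^\tau e^{r\A}\,T_{N,M}(e^{-r\A}u)\,e^{-r\A}\,dr .
$$

\begin{lem}\label{matrix}
The $L^2(\mu_2)$ norm of $\max_{N\leq K}\|G_{N,M}(u)\|$ is $O\big(M^{-1/10}\sqrt{\log(KM)}\big)$.
\end{lem}
\begin{proof}
The kernel of $G_{N,M}$ is $c(n,n')g_{n''}$, where $n''=n-n'$ and
$$
|c(n,n')|\lesssim|b(k,k')|\,(w'')^{-2}\min\big(1,|\tau\Omega|^{-1}\big),\qquad\Omega=\omega(n)-\omega(n')-\omega(n'').
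$$
Put $J=kl'-k'l=k''l-kl''$ and $H=kk'k''$. Then $\Omega=3(H^2-J^2)/H$, so that
$$
|\Omega|\geq3\big||J|-|H|\big| .
$$
When $n$ and $k'$ are fixed and $l'$ varies, $J$ runs through an arithmetic progression with step $|k|$. Therefore
$$
\sum_{l'}\min(1,|\tau\Omega|^{-2})\lesssim1+(\tau|k|)^{-1}\lesssim M^{3/5}L/|k| .
$$
There are $O(M)$ values of $k'$, and $w''\gtrsim M$. By \eqref{kernel},
$$
\nu(n):=\sum_{n'}|c(n,n')|^2\lesssim M\cdot M^2(|k|/L)^{4/5}\cdot M^{-4}\cdot M^{3/5}L/|k|\lesssim M^{-1/5},
$$
where the last step uses $L/|k|\lesssim M$. When $n''$ and $k$ are fixed and $l$ varies, $J$ moves with step $|k''|\geq1$. Hence
$$
\sum_n\nu(n)\lesssim M^2L\tau^{-1}\sum_{n''}(w'')^{-4}\lesssim L^5 .
$$
The column sums obey the same two bounds.

We now use the noncommutative Khintchine inequality \cite{LP}, \cite[Section 9.8]{Pi}. For independent standard Gaussians $g_i$, operators $A_i$ and $p\geq2$, it states, in terms of the Schatten norms $S_p$, that
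$$
\Big(\E\Big\|\sum g_iA_i\Big\|_{S_p}^p\Big)^{1/p}\leq C\sqrt p\,\max\Big(\Big\|\Big(\sum A_iA_i^*\Big)^{1/2}\Big\|_{S_p},\Big\|\Big(\sum A_i^*A_i\Big)^{1/2}\Big\|_{S_p}\Big).
$$
We apply it separately to the parts $k''>0$ and $k''<0$ of $G_{N,M}$. Each $A_{n''}$ is a weighted shift, so the two square functions are diagonal. Their entries are bounded by the row and column sums. We obtain
$$
\Big(\int\|G_{N,M}\|^p\,d\mu_2\Big)^{1/p}\lesssim\sqrt p\,M^{-1/10}L^{6/p}.
$$
Take $p=2+\log(KM)$. Then $L^{6/p}\lesssim1$ for $N\leq K$, and the maximum over the $O(\log K)$ values of $N$ costs only a constant.
\end{proof}

\begin{lem}\label{inclass}
Almost every path of a controlled random solution belongs to $\U_2$.
\end{lem}
\begin{proof}
We first claim that, uniformly in $r\in\R$,
\begin{equation}\label{square}
\int\|e^{r\A}P_M(u^2)\|_{L^\infty}^2\,d\mu_2\lesssim M^{-9/10}.
\end{equation}
Indeed, the value of $\langle\nabla\rangle^{1/40}e^{r\A}P_M(u^2)$ at any point is an unpaired quadratic expression in the $g_n$. Since $\langle n_1+n_2\rangle\lesssim(w_1w_2)^2$, its variance is at most a multiple of
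$$
\sum_{|k_1|\gtrsim M}(w_1w_2)^{-4+1/10}\lesssim M^{-9/10}.
$$
Lemma \ref{orth} and the embedding $W^{1/40,100}(\T^2)\subset L^\infty$ give \eqref{square}.

Let $u$ be a controlled random solution, $|t|\leq T$ and $0\leq r\leq\tau$. By Duhamel's formula, \eqref{timezero} and \eqref{square},
$$
\E\|P_M(u(t-r)-e^{-r\A}u(t))\|_{L^\infty}\lesssim\tau M^{11/20}.
$$
By \eqref{op}, it follows that
$$
\E\|\overline T_{N,M}[u](t)-G_{N,M}(u(t))\|\lesssim M^{-1/20}\,M/L .
$$
The sum of $M/L$ over dyadic $N$ is $O(\log2M)$. Adding Lemma \ref{matrix} and using \eqref{timezero} again, we get
$$
\E\int_{-T}^T\Gamma_K[u]\,dt\lesssim\sqrt{\log K}.
$$
Along $K=2^{2^i}$, the expectations of $(\log K)^{-1}\int_{-T}^T\Gamma_K[u]\,dt$ are summable. These quantities therefore tend to $0$ almost surely. Since $\Gamma_K$ increases with $K$, the same holds along all $K$. The argument applies to $\check u$ as well.
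\end{proof}

\subsection{The difference estimate}
The following deterministic lemma completes the proof of Proposition \ref{uniq}.

\begin{lem}
If $u,\tilde u\in\U_2$ and $u(0)=\tilde u(0)$, then $u=\tilde u$.
\end{lem}
\begin{proof}
By reflection it suffices to consider a time interval $[0,T]$. Let $d$ and $U$ be as in \eqref{diff}. We redefine $d$ to be $0$ for $t<0$, so that \eqref{diff} still holds. Set
$$
f=|\partial_x|^{-2/5}d,\qquad \N(t)=\sup_{t'\leq t}\|f(t')\|_* .
$$
Since $U\in C(\R;B^{9/20})$, we have $\|P_MU\|_{L^\infty}\lesssim M^{-9/20}$ on $[-1,T]$. Below, constants may depend on $u$, $\tilde u$ and $T$.

For every dyadic $N'$,
$$
\|P_{N'}(Ud)\|_{L^2}\lesssim\sum_MM^{-9/20}\max(M,N')^{2/5}\|f\|_*\lesssim(N')^{2/5}\|f\|_* .
$$
Duhamel's formula then gives, for $0\leq r\leq\tau$ and $0\leq t\leq T$,
\begin{equation}\label{modul}
\|1_I(f(t-r)-e^{-r\A}f(t))\|_*\lesssim\tau L\,\N(t)=M^{-3/5}\N(t).
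\end{equation}
From \eqref{diff} we also have the energy identity
$$
N^{-4/5}\|P_Nd(t)\|_{L^2}^2=\sum_M\int_0^t\mathcal F_{N,M}(t')\,dt',\qquad \mathcal F_{N,M}=\langle T_{N,M}(U)f,f\rangle .
$$
Its left hand side is comparable to $\|P_Nf(t)\|_{L^2}^2$. By \eqref{op} and \eqref{form},
\begin{equation}\label{triv}
|\mathcal F_{N,M}(t)|\lesssim M^{11/20}\log(2M)\,\N(t)^2 .
\end{equation}
We use \eqref{triv} directly for $M\leq M_0$, where $M_0$ will be fixed below.

For $M>M_0$ we average in time. Since $\mathcal F_{N,M}$ vanishes for negative times,
$$
\int_0^t\mathcal F_{N,M}\,dt'=\int_0^t\frac1\tau\int_0^\tau\mathcal F_{N,M}(t'-r)\,dr\,dt'+O\Big(\int_{t-\tau}^t|\mathcal F_{N,M}|\,dt'\Big).
$$
By \eqref{triv}, the last term is $O(M^{-1/20}\log(2M)\N(t)^2)$. In the first term we replace $f(t'-r)$ with $e^{-r\A}f(t')$. By \eqref{op}, \eqref{form} and \eqref{modul},
\begin{multline*}
\frac1\tau\int_0^\tau\mathcal F_{N,M}(t'-r)\,dr\\
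=\langle\overline T_{N,M}[U](t')f(t'),f(t')\rangle+O\big(M^{-1/20}\log(2M)\N(t')^2\big).
\end{multline*}
We sum over $M$, using \eqref{form} and the linearity of $\overline T_{N,M}$. This bounds $\|P_Nf(t)\|^2_{L^2}$ for $N\leq K$. For $N>K$ we simply have $\|P_Nf\|^2_{L^2}\lesssim K^{-4/5}$. Altogether,
\begin{multline*}
\N(t)^2\leq CK^{-4/5}+C\,\N(t)^2\sum_{M>M_0}M^{-1/20}\log(2M)\\
+C_{M_0}\int_0^t\big(1+\Gamma_K[u]+\Gamma_K[\tilde u]\big)\N^2\,dt' .
\end{multline*}
We fix $M_0$, independently of $K$, so large that the middle term is at most $\N(t)^2/2$. By Gronwall's lemma and \eqref{class},
$$
\N(T)^2\lesssim K^{-4/5}e^{o(\log K)} .
$$
Letting $K\to\infty$ gives $d=0$ on $[0,T]$.
\end{proof}

\end{document}
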